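\documentclass[11pt]{article}
\usepackage{times,latexsym,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\rmi}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\qed}{\nolinebreak\hspace{\stretch{1}}$\Box$}
\newcommand{\actson}{\curvearrowright}
\newcommand{\barint}{-\!\!\!\!\!\!\int}

\begin{document}

\title{Norm convergence of continuous-time multiple ergodic averages in arbitrary Lie groups}
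\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parindent 0pt

\begin{abstract}
Let $\tau:G\actson(X,\mu)$ be a probability-preserving action of any connected Lie group, and let $\g_1,\ldots,\g_k:\bbR^r\to G$ be polynomial maps. We prove that the averages of
\[(\tau^{\g_1(t)}f_1)(\tau^{\g_2(t)}f_2)\cdots(\tau^{\g_k(t)}f_k),\qquad f_i\in L^\infty(\mu),\]
converge in $L^2(\mu)$ along every F\o lner sequence, and that multiple recurrence holds. This removes the assumption of nilpotency from the known continuous-time theorems. We also prove convergence along curves with coefficients in a Hardy field. For $G=\bbR^D$ this gives a necessary and sufficient condition, and answers a question of Bergelson. As a further consequence, polynomial averages converge for any one-parameter subgroups of a real algebraic group. In place of PET induction the proof climbs a chain of normal subgroups, using the Mautner phenomenon and extensions built from Furstenberg self-joinings.
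\end{abstract}

\parskip 7pt

\section{Introduction}

Multiple ergodic averages for commuting transformations converge in norm, by a theorem of Tao~\cite{Tao}. Austin~\cite{Aus12} proved the polynomial version of this in continuous time: for an action $\tau:\bbR^D\actson(X,\mu)$, polynomials $\bp_i:\bbR\to\bbR^D$ and bounded functions $f_i$, the averages
\[\frac1T\int_0^T(f_1\circ\tau^{\bp_1(t)})\cdots(f_k\circ\tau^{\bp_k(t)})\,\d t\]
converge in $L^2(\mu)$. He later extended this to connected nilpotent Lie groups~\cite{Aus13}. Walsh~\cite{Wal} proved convergence for nilpotent groups in discrete time, and Zorin-Kranich~\cite{Zor} extended Walsh's theorem to polynomial maps from amenable groups into nilpotent groups, along arbitrary F\o lner sequences. Most recently, Liu~\cite{Liu} has treated generalized polynomials in virtually nilpotent groups.

In discrete time this is a natural place to stop. Bergelson and Leibman~\cite{BerLei} showed that convergence and recurrence fail in every finitely generated solvable group of exponential growth. We will see that in continuous time no hypothesis on the Lie group is needed.

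Throughout, $G$ is a connected Lie group, and Lie algebras are denoted by the corresponding gothic letters. Actions are jointly measurable and preserve a probability measure on a standard Borel space. We write $\tau^gf:=f\circ\tau^{g^{-1}}$ for the Koopman representation, which is strongly continuous on $L^2(\mu)$, and $\barint$ for a normalized integral. For a $C^1$ map $\g:\bbR^r\to G$ we put $\omega_j(\g):=\g^{-1}\partial_j\g:\bbR^r\to\fr g$, omitting $j$ for curves. Then
\begin{equation}\label{eq:MC}
\omega_j(\alpha\beta)=\Ad(\beta^{-1})\omega_j(\alpha)+\omega_j(\beta),\qquad \omega_j(\alpha^{-1})=-\Ad(\alpha)\omega_j(\alpha).
\end{equation}
We call $\g$ \textbf{polynomial} if $\Ad(\g^{\pm1})$ and all the $\omega_j(\g)$ are polynomial functions on $\bbR^r$. By~(\ref{eq:MC}) these maps form a group. They include the usual polynomial maps into nilpotent groups, all products of maps $\exp(p(t)Z)$ with $p$ a polynomial and $\ad Z$ nilpotent, and all maps with polynomial entries into a closed subgroup of $\mathrm{SL}_n(\bbR)$. By absorbing $\g(0)$ into the function being averaged, we may always arrange that $\g(0)=e$.

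Let $\Delta\le G^k$ be the diagonal subgroup. For $\vec\g=(\g_1,\ldots,\g_k)$, let $P(\vec\g)$ be the smallest closed subgroup of $G^k$ that contains the image of $\vec\g$ and is normalized by $\Delta$. Given $P\le G^k$, a multilinear map $A:L^\infty(\mu)^k\to L^2(\mu)$ is \textbf{$P$-invariant}, respectively \textbf{equivariant}, if
\begin{align*}
A(\tau^{p_1}f_1,\ldots,\tau^{p_k}f_k)&=A(f_1,\ldots,f_k)&&\forall p\in P,\\
A(\tau^gf_1,\ldots,\tau^gf_k)&=\tau^gA(f_1,\ldots,f_k)&&\forall g\in G.
\end{align*}

\begin{thm}\label{thm:poly}
Let $G$ be any connected Lie group, let $\tau:G\actson(X,\mu)$, and let $\g_1,\ldots,\g_k:\bbR^r\to G$ be polynomial maps with $\g_i(0)=e$.
\begin{itemize}
\item[(i)] For every F\o lner sequence $(\Phi_n)$ in $\bbR^r$ and all $f_1,\ldots,f_k\in L^\infty(\mu)$, the limit
\[A(f_1,\ldots,f_k):=\lim_{n\to\infty}\barint_{\Phi_n}\prod_{i=1}^k\tau^{\g_i(t)}f_i\,\d t\]
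exists in $L^2(\mu)$.
\item[(ii)] The map $A$ depends only on $\tau$ and the group $P(\vec\g)$. It is $P(\vec\g)$-invariant and equivariant.
\item[(iii)] If $\mu(E)>0$ then $\int_EA(1_E,\ldots,1_E)\,\d\mu>0$.
\end{itemize}
\end{thm}

Our second result enlarges the class of maps. In a question recorded in \cite[Section 4]{Aus12}, Bergelson asked whether the polynomials $\bp_i$ can be replaced by more general functions, such as those of a Hardy field. A \textbf{Hardy field} $K$ is a field of germs at $+\infty$ of real functions that is closed under differentiation. Its members are eventually monotone and of constant sign, so they have limits in $[-\infty,\infty]$. After enlarging $K$ we may, and will, assume that it contains $\bbR$ and is closed under antiderivatives, exponentials and square roots of positive elements~\cite{Ros}.

\begin{thm}\label{thm:Hardy}
Let $G$ be any connected Lie group. Let $\g_1,\ldots,\g_k:[1,\infty)\to G$ be $C^1$ curves for which the coordinates of all the $\omega(\g_i)$ and the entries of all the $\Ad(\g_i)$ lie in a Hardy field $K$. Let $M\subset K$ be the finite-dimensional real vector space spanned by the products of one coordinate of some $\omega(\g_i)$ with at most $4k\dim G$ entries of the matrices $\Ad(\g_j^{\pm1})$. Suppose that $W\in K$ satisfies $W'>0$ and $W\to\infty$, and that
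\begin{equation}\label{eq:gap}
\hbox{every }v\in M\hbox{ either is integrable or satisfies }\ |v|\,W/W'\to\infty.
\end{equation}
Then for every $\tau:G\actson(X,\mu)$ and all $f_1,\ldots,f_k\in L^\infty(\mu)$ the averages
\[\frac1{W(T)}\int_1^T\prod_{i=1}^k\tau^{\g_i(t)}f_i\;W'(t)\,\d t\]
converge in $L^2(\mu)$ as $T\to\infty$. Moreover, a weight $W$ satisfying~(\ref{eq:gap}) always exists.
\end{thm}

There is no upper bound here on the growth of the curves, and no independence assumption. Ordinary Ces\`aro averages correspond to $W(t)=t$, and for these we obtain the following.

\begin{cor}\label{cor:main}
In each of the following cases the averages $\barint_1^T\prod_i\tau^{\g_i(t)}f_i\,\d t$ converge in $L^2(\mu)$ for all actions and all bounded functions.
\begin{itemize}
\item[(a)] $G=\bbR^D$, the $kD$ coordinates of the curves $\g_i$ lie in a Hardy field, and every real linear combination $a$ of these coordinates either is bounded or satisfies $|a(t)|/\log t\to\infty$. For curves with coordinates in a Hardy field this condition is also necessary.
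\item[(b)] $G$ is arbitrary, and each $\g_i$ is a finite product of curves $\exp(a(t)Z)$, where $\ad Z$ has only real eigenvalues and $a$ is a real linear combination of powers $t^\alpha$, $\alpha\ge0$.
\item[(c)] $G$ is the identity component of a real linear algebraic group, or is semisimple with finite centre, and $\g_i(t)=\exp(a_i(t)Z_i)$, with $a_i$ as in (b) and with arbitrary $Z_1,\ldots,Z_k\in\fr g$.
\end{itemize}
\end{cor}

For example, (c) covers any $k$ one-parameter subgroups of the $ax+b$ group, although that group contains countable subgroups to which the counterexamples of~\cite{BerLei} apply.

Both theorems are proved by induction on $k$. The result for $k-1$ functions provides a Furstenberg self-joining on $X^k$ that is invariant under a large subgroup $H\le G^k$. On a suitably short time scale, $\vec\g$ looks like a one-parameter subgroup of $H$. By the Mautner phenomenon, invariance under that subgroup implies invariance under its normal closure, so we may divide by the normal closure and repeat. The process stops because $\dim H$ is finite, and this takes over the role of nilpotency. In Section~\ref{sec:reform} we reduce all the results above to one statement about sequences of measures on $H$, and in Section~\ref{sec:ind} we prove that statement.

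Several of the ingredients come from earlier work. Using the Furstenberg self-joining as an extension, and carrying its off-diagonal invariance through an induction, are ideas of Austin~\cite{Aus10,Aus12,Aus13}, and the passage to normal closures appears for nilpotent groups in~\cite{Aus13}. Our splitting of a function into a dual function and an error is in the spirit of~\cite{Tao,Wal}. Extracting a one-parameter group from a curve goes back to Shah~\cite{Sha} and to Peterzil and Steinhorn~\cite{PetSte}. The factorization of curves in Subsection~\ref{subs:Hardy} resembles the `hull and correcting curve' that Bersudsky, Shah and Xing~\cite{BSX} use on homogeneous spaces. The use of weights $W$ follows Bergelson, Moreira and Richter~\cite{BMR}.

We should also compare some neighbouring results. Multiple averages along Hardy sequences of polynomial growth have been studied for a single transformation in~\cite{Fra10,BMR,Tsi}, and for commuting transformations under independence assumptions in~\cite{DKKST}. Results of this kind can be transferred to flows by the method of~\cite{BLM}. The discrete problems have arithmetic difficulties of their own, and our theorems do not imply those results. Outside nilpotent groups, Mozes~\cite{Moz} proved mixing of all orders for mixing actions of a class of Lie groups that includes the semisimple groups with finite centre. Pointwise convergence is known for certain non-commuting flows run at sufficiently different speeds~\cite{Fra23,HSX}. We assume neither mixing nor any separation of speeds, but we obtain convergence only in norm.

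\section{Reformulating the problem}\label{sec:reform}

By multilinearity it suffices to prove convergence for real-valued functions.

\subsection{Flagged sequences of measures}

Let $H$ be a connected Lie group and $P$ a closed connected normal subgroup. Write $\mathcal U(H/P)$ for the class of bounded maps $\Psi$ from $H/P$ to a Hilbert space such that $\sup_h\|\Psi(hu)-\Psi(h)\|\to0$ as $u\to e$. We regard these also as maps on $H$. The class is stable under right translations. Below, the index of a `sequence' may tend to infinity through either integers or reals.

\begin{dfn}[Drift direction; flagged sequence]
Let $(\nu_n)$ be a sequence of probability measures on $H$. A \textbf{drift direction modulo $P$} is a non-zero $Y\in\fr h/\fr p$ such that $\ad Y$ has only real eigenvalues on $\fr h/\fr p$ and
\begin{equation}\label{eq:drift}
\int\big(\Psi(h\exp sY)-\Psi(h)\big)\,\d\nu_n(h)\to0\qquad\forall s\in\bbR,\ \Psi\in\mathcal U(H/P).
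\end{equation}
We write $\langle P,Y\rangle$ for the preimage in $H$ of the smallest closed normal subgroup of $H/P$ containing $\exp\bbR Y$.

The sequence is \textbf{flagged with top group $P$} if there is a chain
\[\{e\}=P_0<P_1<\cdots<P_m=P,\qquad P_{\ell+1}=\langle P_\ell,Y_\ell\rangle,\]
with $m\ge0$, in which $Y_\ell$ is a drift direction modulo $P_\ell$, and if the images of the $\nu_n$ in $H/P$ converge weakly to $\delta_e$.
\end{dfn}

The group $\langle P,Y\rangle$ is closed, connected and normal, and has larger dimension than $P$. It suffices to check~(\ref{eq:drift}) for $s>0$, since $\Psi$ may be translated. If every $\nu_n$ is translated on the right by $b^{-1}\in H$, then $Y$ is replaced by $\Ad(b)Y$, and $\langle P,Y\rangle$ is unchanged.

We will find drift directions using the following observation. If $\alpha_n$ are $C^1$ curves in a Lie group, then
\begin{equation}\label{eq:ODE}
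\int_0^s|\omega(\alpha_n)-Y|\to0\quad\Longrightarrow\quad\alpha_n(0)^{-1}\alpha_n(u)\to\exp uY\ \hbox{ uniformly on }[0,s].
\end{equation}
Indeed, by~(\ref{eq:MC}) the length of $u\mapsto\alpha_n(u)\exp(-uY)$ in a left-invariant metric tends to $0$.

Here is the statement to which everything will be reduced.

\begin{thm}\label{thm:flag}
Let $\tau:G\actson(X,\mu)$, let $H$ be a closed connected group with $\Delta\le H\le G^k$, and let $\lambda$ be an $H$-invariant coupling of $k$ copies of $\mu$. Let $(\nu_n)$ be a flagged sequence on $H$ with top group $P$ such that
\begin{equation}\label{eq:join}
\int_H\int_X\prod_{i=1}^k\tau^{h_i}f_i\,\d\mu\,\d\nu_n(h)\to\int f_1\otimes\cdots\otimes f_k\,\d\lambda\qquad\forall f_i\in L^\infty(\mu).
\end{equation}
Then $\int_H\prod_i\tau^{h_i}f_i\,\d\nu_n(h)$ converges in $L^2(\mu)$ for all bounded $f_i$, and the limit is $P$-invariant and equivariant. It is the same for all flagged sequences with top group $P$ that satisfy~(\ref{eq:join}).
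\end{thm}

The coupling will always come from averages of one function fewer. Suppose that $A'$ is the limit of some sequence of averages of $\prod_{i<k}\tau^{g_i}f_i$, and that it is equivariant and invariant under a connected group $P'\le G^{k-1}$. When $k=1$ we take $A'=1$. The set of couplings is compact for convergence on products of bounded functions, so
\begin{equation}\label{eq:Fberg}
\int f_1\otimes\cdots\otimes f_k\,\d\lambda:=\int f_k\cdot A'(f_1,\ldots,f_{k-1})\,\d\mu
\end{equation}
defines a coupling, the \textbf{Furstenberg self-joining}. Its stabilizer in $G^k$ is closed, by strong continuity. Hence $\lambda$ is invariant under the closed connected group generated by $\Delta$ and $P'\times\{e\}$. Condition~(\ref{eq:join}) will follow from the identity
\begin{equation}\label{eq:rel}
\int_X\prod_{i\le k}\tau^{h_i}f_i\,\d\mu=\int_Xf_k\prod_{i<k}\tau^{h_k^{-1}h_i}f_i\,\d\mu.
\end{equation}

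\subsection{Polynomial maps}

Fix a F\o lner sequence $(\Phi_n)$ in $\bbR^r$, and write $\bar d(S):=\limsup_n|S\cap\Phi_n|/|\Phi_n|$.

\begin{lem}\label{lem:cubes}
Let $\g:\bbR^r\to H$ be polynomial with $\g(0)=e$, and let $P$ be the smallest closed normal subgroup containing its image. Let $S_L$, $L\in\bbN$, be Borel sets with $\bar d(S_L)>0$. Then there are points $t_L\in S_L$ such that, along some infinite set of $L$, the images under $\g$ of the uniform measures on the cubes $t_L+[0,L]^r$ form a flagged sequence with top group $P$.
\end{lem}

\textbf{Proof}\quad We first record a fact about a non-zero vector-valued polynomial $q$ on $\bbR^r$. There is $c>0$ such that, for each $L$, all $t$ outside a set with $\bar d=0$ satisfy
\begin{equation}\label{eq:flat}
|q(t)|\ge c\quad\hbox{and}\quad|q(t+x)-q(t)|\le|q(t)|/L\quad\forall x\in[0,2L]^r.
\end{equation}
This is clear if $q$ is constant. Otherwise let $d=\deg q$, take a cube of large side $R$, and let $N$ be the supremum of $|q|$ on it. Rescaling and the equivalence of norms on polynomials of degree at most $d$ give $R^d=O(N)$, and also $|\nabla q|=O(N/R)$ on the tripled cube. By the Remez inequality~\cite{BruGan}, $|q|\ge R^{-1/2}N$ outside a proportion $O(R^{-1/(2d)})$ of the cube. The constants do not depend on the cube. So the proportion of the cube on which~(\ref{eq:flat}) fails tends to $0$ as $R\to\infty$, uniformly in its position, and this implies the fact.

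We now build the chain, shrinking the sets $S_L$ and the infinite set of indices $L$ at each step. Suppose that $P_\ell\le P$ has been found and $P_\ell\ne P$. The image $\bar\g$ of $\g$ in $H/P_\ell$ is not constant, so some $q:=\omega_j(\bar\g)$ is a non-zero polynomial with values in $\fr p/\fr p_\ell$. Since $\bar d$ is finitely subadditive, we may shrink $S_L$, keeping $\bar d(S_L)>0$, so that~(\ref{eq:flat}) holds on it and $q/|q|$ stays within $1/L$ of a single unit vector of $\fr p/\fr p_\ell$. Passing to a subsequence of $L$, we may assume that these unit vectors converge to some $Y$.

Whichever points $t_L\in S_L$ are eventually chosen, put $\delta_L:=1/|q(t_L)|\le1/c$. For fixed $s>0$ we have $\delta_Lq(t+u\delta_Le_j)\to Y$ uniformly in $t\in t_L+[0,L]^r$ and $u\in[0,s]$. So by~(\ref{eq:ODE})
\[\bar\g(t)^{-1}\bar\g(t+u\delta_Le_j)\to\exp uY\]
with the same uniformity. The cubes are asymptotically invariant under bounded translations, and~(\ref{eq:drift}) follows. Applying $\Ad$ to the last display with $t=t_L$ shows that $u\mapsto e^{u\,\ad Y}$ is a limit of polynomials of bounded degree, so $\ad Y$ is nilpotent. Thus $Y$ is a drift direction modulo $P_\ell$, and it remains one after any further shrinking.

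Put $P_{\ell+1}:=\langle P_\ell,Y\rangle\le P$. The dimension has increased, so we reach $P$ after finitely many steps. All the measures are supported on $P$, and so the sequence is flagged. \qed

\textbf{Proof of Theorem~\ref{thm:poly}(i) and (ii) from Theorem~\ref{thm:flag}}\quad We use induction on $k$, starting from the empty product. Let $P':=P((\g_k^{-1}\g_i)_{i<k})$, let $A'$ be the limit for this shorter tuple, and define $\lambda$ by~(\ref{eq:Fberg}). The group $P'$ is connected, and $\lambda$ is invariant under
\[H:=\Delta\cdot(P'\times\{e\})=\{h\in G^k:\ (h_k^{-1}h_i)_{i<k}\in P'\}.\]
This is the closed group generated by $\Delta$ and the image of $\vec\g$. It follows that $P:=P(\vec\g)$ is the smallest closed normal subgroup of $H$ containing that image. It also follows that $P$ determines $H$, hence $P'$, and hence, by induction, $\lambda$.

By~(\ref{eq:rel}), the image under $\vec\g$ of the uniform measures on any F\o lner sequence satisfies~(\ref{eq:join}). The map $\vec\g$ is polynomial as a map into $H$, so Lemma~\ref{lem:cubes} with $S_L=\bbR^r$ gives at least one such image that is flagged with top group $P$. Let $A$ be the limit provided by Theorem~\ref{thm:flag}. It has all the properties in (ii).

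Fix the $f_i$, and put
\[\psi(t):=\prod_i\tau^{\g_i(t)}f_i-A(f_1,\ldots,f_k),\qquad\psi_L(t):=\barint_{t+[0,L]^r}\psi.\]
Suppose that $\limsup_n\|\barint_{\Phi_n}\psi\|_2>\eps>0$. For each $L$ the F\o lner property gives $\barint_{\Phi_n}(\psi_L-\psi)\to0$, so the set $S_L:=\{t:\|\psi_L(t)\|_2\ge\eps\}$ has $\bar d(S_L)>0$. Choose $t_L\in S_L$ by Lemma~\ref{lem:cubes}. The last assertion of Theorem~\ref{thm:flag} gives $\psi_L(t_L)\to0$ along the resulting subsequence, which is a contradiction. \qed

\textbf{Proof of Theorem~\ref{thm:poly}(iii)}\quad We will find a tuple with values in a nilpotent subgroup of $G$ that has the same group $P:=P(\vec\g)$, and therefore the same limit.

Let $\fr n$ be the nilradical of $\fr g$. Write $\fr g/\fr n=\fr s\oplus\fr k\oplus\fr z$, where $\fr s$ is a sum of non-compact simple ideals, $\fr k$ is compact semisimple and $\fr z$ is central. Let $\fr g_+$ be the preimage of $\fr s$.

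Every polynomial map $\g$ has $\omega_j(\g)\in\fr g_+$. Indeed, $\Ad(\g)$ acts on $\fr k$ by a bounded polynomial, hence by a constant, so the $\fr k$-component of $\omega_j(\g)$ vanishes. On each composition factor $V$ of the $G$-module $\fr g\otimes\bbC$, the determinant of $\Ad(\g)$ is a polynomial with polynomial reciprocal. It is therefore constant, and so $\omega_j(\g)$ has trace zero on $V$. Now $\fr n$ acts trivially on $V$, $\fr s\oplus\fr k$ acts with trace zero, and $\fr z$ acts by scalars. So the $\fr z$-component acts trivially on every $V$. It vanishes, because an $\ad$-nilpotent element of the radical lies in $\fr n$.

Choose an $\bbR$-diagonalizable element of $\fr s$ with a non-zero component in each simple ideal. Let $\fr u\subset\fr g_+$ be the preimage of the sum of its positive eigenspaces in $\fr s$. This is a subalgebra whose elements act nilpotently on every $V$, and so on $\fr g$. In particular its analytic subgroup $U$ is nilpotent. Put $\fr a:=\fr p\cap\fr u^k$.

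Under the diagonal action of $\fr g$, the subspace $\fr a$ generates the module $\fr p\cap\fr g_+^k$. To see this, note that $\fr a$ contains $\fr p\cap\fr n^k$. The image of $\fr p\cap\fr g_+^k$ in $\fr s^k$ is a sum of irreducible modules, each isomorphic to a simple ideal of $\fr s$. Each of them contains an eigenvector of our chosen element with positive eigenvalue, and this vector lies in the image of $\fr a$.

Let $Z_1,\ldots,Z_d$ be a basis of $\fr a$, and put $\vec\alpha(t):=\exp(\sum_jt^jZ_j)$. This is a polynomial curve with values in $U^k\cap P$. The values of $\omega(\vec\alpha)$ lie in $\fr a$ and span it modulo $[\fr a,\fr a]$, so they generate the nilpotent algebra $\fr a$. Hence the Lie algebra of $P(\vec\alpha)$ contains $\fr a$, then $\fr p\cap\fr g_+^k$, and then all values of the $\omega_j(\vec\g)$. Thus $P(\vec\alpha)=P$, and by (ii)
\[c:=\int_EA(1_E,\ldots,1_E)\,\d\mu=\lim_{T\to\infty}\barint_0^T\phi,\qquad\phi(t):=\mu\Big(E\cap\bigcap_i\tau^{\alpha_i(t)}E\Big).\]

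Leibman's multiple recurrence theorem~\cite{Lei} states the following. If $\mu(E)>0$ and each $g_i(n)$ is a finite product of terms $g^{p(n)}$, with $g$ in a fixed nilpotent group of measure-preserving transformations and $p$ an integer polynomial vanishing at $0$, then $\liminf_N\frac1N\sum_{n\le N}\mu(E\cap\bigcap_ig_i(n)E)>0$. Mal'cev coordinates on the universal cover of $U$ show that $n\mapsto\alpha_i(sn)$ has this form for every real $s$. Since $\int_0^1\phi(sn)\,\d s\to c$, Fatou's lemma gives
\[c\ge\int_0^1\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\phi(sn)\,\d s>0,\]
as required. \qed

\subsection{Curves from a Hardy field}\label{subs:Hardy}

Fix the data of Theorem~\ref{thm:Hardy}. Put $\g_{k+1}:=e$, and for $0\le j\le k$ let
\[\vec\g^{(j)}:=(\g_{j+1}^{-1}\g_1,\ldots,\g_{j+1}^{-1}\g_j),\]
so that $\vec\g^{(k)}$ is the original tuple. By~(\ref{eq:MC}), any product of a coordinate of $\omega(\vec\g^{(j)})$ with at most $2j\dim G-2$ entries of $\Ad(\vec\g^{(j)})^{\pm1}$ lies in $M$.

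All curves in this subsection are $C^1$. A curve $\beta$ has \textbf{finite length} if $\omega(\beta)$ is integrable. Such a curve converges at infinity, and a product of two such curves has finite length. For a curve $\eta$, let $\nu_T^\eta$ be the image under $\eta$ of the normalization of the measure $W'(t)\,\d t$ on $[1,T]$.

\begin{lem}\label{lem:dich}
Let $H$ be closed and connected with $\Delta\le H\le G^j$. Suppose that $\vec\g^{(j)}=\eta\beta$, where $\eta$ takes values in $H$ and $\beta$ has finite length. Let $P$ be a closed connected normal subgroup of $H$. Then either the image $\bar\eta$ of $\eta$ in $H/P$ has finite length, or $(\nu_T^\eta)$ has a drift direction modulo $P$.
\end{lem}

\textbf{Proof}\quad We do not know that the coefficients of $\eta$ lie in a Hardy field, so we must read its behaviour from $\vec\g:=\vec\g^{(j)}$. Multiplying $\vec\g$ and $\beta$ on the right by a constant preserves the property of $M$ noted above, so we may assume that $\beta\to e$. We may also assume that $d:=\dim P<\dim H$.

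\quad\textbf{Step 1: the velocity of $\bar\eta$.}\quad Since $H\ge\Delta$, it projects onto each factor of $G^j$. So the composition factors of $\fr g^j$ as an $H$-module are composition factors of the $G$-module $\fr g$, pulled back through coordinate projections. By the Jordan--H\"older theorem the same holds for the submodule $\fr p$. Multiplying the determinants on these factors, we see that $h\mapsto\det(\Ad(h)|_{\fr p})$ extends to a homomorphism $\chi:G^j\to\bbR^\times$ that is a polynomial of degree $d$ in the entries of $\Ad$.

Let $\bp$ span $\Lambda^d\fr p$, and identify $\fr h/\fr p$ with $\fr h\wedge\bp\subset\Lambda^{d+1}\fr g^j$. The function
\[\xi:=\chi(\vec\g)\;\omega(\vec\g)\wedge\Ad(\vec\g^{\,-1})\bp\]
has its coordinates in $M$. Let $B:=\chi(\beta)\Ad(\beta^{-1})$, acting on $\Lambda^{d+1}\fr g^j$, so that $B(t)$ tends to the identity. From~(\ref{eq:MC}) and $\Ad(\eta^{-1})\bp=\chi(\eta)^{-1}\bp$ we get
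\[\omega(\bar\eta)=\omega(\eta)\wedge\bp=B^{-1}\xi+O(|\omega(\beta)|).\]
If $\xi$ is integrable then $\bar\eta$ has finite length. Otherwise let $v\in M$ be the eventually largest among the absolute values of the coordinates of $\xi$. Then $v$ is not integrable, $\xi/v$ converges to some $Y\ne0$, and
\begin{equation}\label{eq:vel}
\omega(\bar\eta)=v\cdot(Y+o(1))+O(|\omega(\beta)|).
\end{equation}
Since $\liminf|\omega(\beta)|/v=0$, this also shows that $Y\in\fr h/\fr p$.

\quad\textbf{Step 2: asymptotic invariance.}\quad Choose $t_0$ beyond which $v>0$ and $W'/v$ is monotone. Put
\[\sigma(t):=\int_{t_0}^tv,\qquad\zeta:=\bar\eta\circ\sigma^{-1},\qquad\rho:=(W'/v)\circ\sigma^{-1}.\]
Fix $s>0$. By~(\ref{eq:vel}), $\int_u^{u+s}|\omega(\zeta)-Y|\to0$ as $u\to\infty$, so~(\ref{eq:ODE}) gives
\begin{equation}\label{eq:PS}
\zeta(u)^{-1}\zeta(u+s)\to\exp sY.
\end{equation}
Given $\Psi\in\mathcal U(H/P)$, put $\phi:=\Psi\circ\zeta$. Then $\Psi(\zeta(u)\exp sY)-\phi(u+s)\to0$. The substitution $u=\sigma(t)$ turns $W'(t)\,\d t$ into $\rho(u)\,\d u$. Since $\phi(u+s)-\phi(u)$ is the derivative of $\int_u^{u+s}\phi$ and $\rho$ is monotone, integration by parts gives
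\[\Big\|\int_0^{\sigma(T)}\big(\phi(u+s)-\phi(u)\big)\rho(u)\,\d u\Big\|\le2s\|\phi\|_\infty\Big(\rho(0)+\frac{W'(T)}{v(T)}\Big).\]
By~(\ref{eq:gap}) this is $o(W(T))$, which proves~(\ref{eq:drift}).

\quad\textbf{Step 3: the eigenvalues.}\quad Fix a linear projection $\Pi$ of $\Lambda^{d+1}\fr g^j$ onto $\fr h/\fr p$. The endomorphism
\[C:=\Pi\,\chi(\vec\g)\Ad(\vec\g^{\,-1})|_{\fr h/\fr p}=\Pi B\,\Ad(\bar\eta^{-1})=(I+o(1))\Ad(\bar\eta^{-1})\]
has entries in $K$ and is eventually invertible. By~(\ref{eq:PS}), $C(t)C(t')^{-1}\to e^{s\,\ad Y}$ when $\sigma(t')=\sigma(t)+s$ and $t\to\infty$. The Gram--Schmidt process gives $C=QR$, with $R$ upper triangular and with $Q$ orthogonal and having entries in $K$. Being bounded, $Q(t)$ converges to some $Q_\infty$. Therefore
\[Q_\infty^{-1}e^{s\,\ad Y}Q_\infty=\lim R(t)R(t')^{-1}\]
is a real upper triangular matrix for every $s>0$. Differentiating at $s=0$ shows that $\ad Y$ has only real eigenvalues. \qed

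\textbf{Proof of Theorem~\ref{thm:Hardy} from Theorem~\ref{thm:flag}}\quad We prove the following by induction on $j$, the case $j=0$ being empty.
\begin{quote}
There are a closed connected group $P\le G^j$ and a factorization of $\vec\g^{(j)}$ as a curve in $P$ times a curve of finite length, such that the $W$-weighted multiple averages along the first curve converge to a $P$-invariant and equivariant limit.
\end{quote}
The case $j=k$ suffices. Indeed, by strong continuity, a convergent right-hand factor may be replaced by its limit and then absorbed into the $f_i$.

Let $\vec\g^{(j-1)}=\eta_0\beta_0$, $P'$ and $A'$ be given by the case $j-1$. Define $\lambda$ on $X^j$ by~(\ref{eq:Fberg}), and let $H$ be the closed group generated by $\Delta$ and $P'\times\{e\}$. With $\g:=\g_{j+1}^{-1}\g_j$ we have
\[\vec\g^{(j)}=\eta\beta,\qquad\eta:=(\g,\ldots,\g)\cdot(\eta_0,e)\in H,\qquad\beta:=(\beta_0,e),\]
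and $(\nu_T^\eta)$ satisfies~(\ref{eq:join}) by~(\ref{eq:rel}). Starting from $P_0=\{e\}$, apply Lemma~\ref{lem:dich} repeatedly, putting $P_{\ell+1}:=\langle P_\ell,Y_\ell\rangle$ whenever it gives a drift direction $Y_\ell$. The dimensions increase, so we arrive at a group $P=P_m$ for which the image $\bar\eta$ in $H/P$ has finite length.

Choose a linear section $\iota:\fr h/\fr p\to\fr h$, and solve $\omega(\beta_1)=\iota\,\omega(\bar\eta)$ in $H$ with $\beta_1(1)=\eta(1)$. Then $\beta_1$ is a lift of $\bar\eta$ of finite length. Let $b\in H$ be its limit. The sequence $(\nu_T^{\eta b^{-1}})$ is flagged with top group $P$, and it satisfies~(\ref{eq:join}) because $\lambda$ is $H$-invariant. By Theorem~\ref{thm:flag}, the averages along $\eta b^{-1}$ converge to a $P$-invariant and equivariant limit. The curve $\eta_1:=\eta\beta_1^{-1}$ lies in $P$. It differs from $\eta b^{-1}$ by a right-hand factor tending to $e$, so it gives the same limit. The factorization $\vec\g^{(j)}=\eta_1\cdot(\beta_1\beta)$ completes the induction.

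It remains to find a suitable $W$. If all of $M$ is integrable, take $W(t)=t$. Otherwise, since $M$ is finite-dimensional, its members have only finitely many orders of growth. Choose an eventually positive $v_0$ of the smallest order among the non-integrable members, and let $W'=v_0$ near infinity. \qed

\textbf{Proof of Corollary~\ref{cor:main}}\quad (a) Here $M$ consists of the derivatives $a'$ of the linear combinations $a$. Such a derivative is integrable exactly when $a$ is bounded, and $\lim a(t)/\log t=\lim ta'(t)$ by l'H\^opital's rule. So the stated condition is~(\ref{eq:gap}) for $W(t)=t$.

If it fails, then some $a=\sum_j\theta_j\cdot\g_j$, with $\theta_j\in\bbR^D$, is unbounded and has $ta'(t)\to c\in\bbR$. Integrating $(te^{\rmi a})'=(1+\rmi ta')e^{\rmi a}$ gives
\[\barint_1^Te^{\rmi a(t)}\,\d t=\frac{e^{\rmi a(T)}}{1+\rmi c}+o(1),\]
which diverges. Hence the multiple averages diverge for an action by rotations on a $k$-torus and characters $f_j$ with $\tau^xf_j=e^{\rmi\theta_j\cdot x}f_j$.

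(b) Let $b$ range over the real linear combinations of positive powers of $t$. The entries of $\Ad(\g_i^{\pm1})$ lie in the ring spanned by the functions $t^\alpha e^{b(t)}$ with $\alpha\ge0$. By~(\ref{eq:MC}), $M$ lies in the span of the functions $t^{\alpha-1}e^{b(t)}$ with $\alpha>0$. All of these belong to one Hardy field. Distinct functions of the latter kind have distinct orders of growth, so every non-zero $v\in M$ is asymptotic to a multiple of one of them. If $b\to-\infty$ then $v$ is integrable, and otherwise $t|v(t)|\to\infty$.

(c) In these groups the real Jordan decomposition gives $Z_j=Z_j'+Z_j''$, where the summands commute, $\ad Z_j'$ has real eigenvalues, and the closure of $\exp\bbR Z_j''$ is a compact torus. Convolving $f_j$ with Fej\'er kernels on that torus approximates it in $L^2(\mu)$, without increasing its supremum norm, by finite sums of bounded eigenfunctions. So we may assume that $\tau^{\exp sZ_j''}f_j=e^{\rmi\theta_js}f_j$. The integrand is then
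\[e^{\rmi\sum_j\theta_ja_j(t)}\prod_j\tau^{\exp(a_j(t)Z_j')}f_j.\]
Now apply (b) to the action of $G\times\bbR$ on $X\times\bbR/2\pi\bbZ$, with the additional curve $(e,\sum_j\theta_ja_j)$ and a character of the circle as the additional function. \qed

\section{The induction along a flag}\label{sec:ind}

We now prove Theorem~\ref{thm:flag}. Fix $H$, its subgroups $\Delta$ and $P$, and the collection $\mathcal N$ of all flagged sequences with top group $P$ that satisfy~(\ref{eq:join}).

\subsection{Configurations}

We need a setting that is preserved when we pass to extensions. It keeps the group $H$, but forgets its embedding in $G^k$.

\begin{dfn}[Configuration]
A \textbf{configuration} consists of:
\begin{itemize}
\item spaces $(X,\mu)$ and $(X_1,\mu_1),\ldots,(X_k,\mu_k)$, each carrying $k$ actions of $H$, denoted by $\tau_1,\ldots,\tau_k$, which agree on $\Delta$ but need not commute;
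\item measure-preserving maps $\pi_i:X\to X_i$ that intertwine each $\tau_j$;
\item a coupling $\lambda$ of $\mu_1,\ldots,\mu_k$ that is invariant under $\vec\tau:=\tau_1\times\cdots\times\tau_k$ and under each $\tau_j^{\times k}$.
\end{itemize}
For a tuple $f=(f_1,\ldots,f_k)$ with $f_i\in L^\infty(\mu_i)$ we write
\[\Psi_f(h):=\prod_{i=1}^k(\tau_i^hf_i)\circ\pi_i\in L^2(\mu),\qquad f^\otimes:=f_1\otimes\cdots\otimes f_k.\]
We require that for all such tuples and all $(\nu_n)\in\mathcal N$,
\begin{equation}\label{eq:conf}
\int_H\int_X\Psi_f\,\d\mu\,\d\nu_n\to\int f^\otimes\,\d\lambda.
\end{equation}
\end{dfn}

The data of Theorem~\ref{thm:flag} form a configuration with $X_i=X$ and $\tau_j^h=\tau^{h_j}$.

For a subgroup $U\le H$, let $\sfE_U$ be the orthogonal projection of $L^2(\lambda)$ onto the $\vec\tau(U)$-invariant functions. The next lemma serves as our van der Corput estimate.

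\begin{lem}\label{lem:vdC}
Let $(\nu_n)\in\mathcal N$, and suppose that $\int(\Psi_f(gu)-\Psi_f(g))\,\d\nu_n(g)\to0$ for every $u\in U$. Then
\[\limsup_n\Big\|\int\Psi_f\,\d\nu_n\Big\|_2\le\|\sfE_Uf^\otimes\|_{L^2(\lambda)}.\]
\end{lem}

\textbf{Proof}\quad Take finitely many $u_a\in U$ and weights $c_a\ge0$ with sum $1$. By the hypothesis and the Cauchy--Schwarz inequality, the square of the left-hand side is at most
\[\lim_n\int\Big\|\sum_ac_a\Psi_f(gu_a)\Big\|_2^2\,\d\nu_n(g)=\Big\|\sum_ac_a\vec\tau^{\,u_a}f^\otimes\Big\|_{L^2(\lambda)}^2.\]
The equality comes from expanding the square and applying~(\ref{eq:conf}) to the tuples $(\tau_i^{u_a}f_i\cdot\tau_i^{u_b}f_i)_i$. Finally, $\sfE_Uf^\otimes$ lies in the closed convex hull of the $U$-orbit of $f^\otimes$, as its element of least norm. \qed

\subsection{The Mautner phenomenon}

We use the following theorem of Moore~\cite{Moo}.

\begin{thm}[Mautner phenomenon]\label{thm:Moore}
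Let $Q$ be a connected Lie group and $Y\in\fr q$. Let $\fr j$ be the smallest ideal such that $\{e^{s\,\ad Y}:s\in\bbR\}$ has compact closure in $\mathrm{GL}(\fr q/\fr j)$. In any continuous unitary representation of $Q$, a vector fixed by $\exp\bbR Y$ is fixed by $\exp\fr j$. \qed
\end{thm}

If $\ad Y$ has only real eigenvalues, then compactness forces $\ad Y=0$ on $\fr q/\fr j$. In that case $\bbR Y+\fr j$ is an ideal, and so the vector is fixed by the smallest closed normal subgroup containing $\exp\bbR Y$.

Now fix $(\nu_n)\in\mathcal N$, with its chain $P_0<\cdots<P_m=P$ and directions $Y_\ell$.

\begin{dfn}[Level; depth]
A tuple $f$ has \textbf{level} $(\ell_1,\ldots,\ell_k)\in\{0,\ldots,m\}^k$ if each $f_i$ is $\tau_i(P_{\ell_i})$-invariant. The \textbf{depth} of this level is $\sum_i(m-\ell_i)$.
\end{dfn}

Every tuple has level $(0,\ldots,0)$. Our induction will be on the depth, over all configurations at once.

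\begin{lem}\label{lem:small}
If $f$ has level $(\ell_i)_i$ and $\ell:=\min_i\ell_i<m$, then for every $h\in H$
\[\limsup_n\Big\|\int\Psi_f(gh)\,\d\nu_n(g)\Big\|_2\le\|\sfE_{P_{\ell+1}}f^\otimes\|_{L^2(\lambda)}.\]
\end{lem}

\textbf{Proof}\quad The groups of the chain are normal, so replacing $f$ by $(\tau_i^hf_i)_i$ changes neither the level nor the right-hand side. We may therefore take $h=e$. The map $\Psi_f$ descends to $H/P_\ell$, and
\[\|\Psi_f(gu)-\Psi_f(g)\|_2\le\sum_i\|\tau_i^uf_i-f_i\|_2\prod_{j\ne i}\|f_j\|_\infty,\]
so $\Psi_f\in\mathcal U(H/P_\ell)$. By~(\ref{eq:drift}), Lemma~\ref{lem:vdC} applies to the preimage $U\le H$ of $\exp\bbR Y_\ell$. Theorem~\ref{thm:Moore}, applied to the representation of $H/P_\ell$ on the $\vec\tau(P_\ell)$-invariant functions in $L^2(\lambda)$, gives $\sfE_U=\sfE_{P_{\ell+1}}$. \qed

\subsection{An extension that lowers the depth}

\begin{prop}\label{prop:ext}
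Let $f$ have level $(\ell_i)_i$ with $\ell:=\min_i\ell_i<m$, and let $\eps>0$. Then there are
\begin{itemize}
\item a tuple $f^\circ$ of the same level in the same configuration, with $\|\sfE_{P_{\ell+1}}(f^\circ)^\otimes\|_2\le\eps$,
\item a configuration on a space $\tilde X$, with a measure-preserving map $\pi:\tilde X\to X$ that intertwines each of the $k$ actions, and
\item a tuple $\tilde f$ in the new configuration, having a level of smaller depth,
\end{itemize}
such that
\begin{equation}\label{eq:decomp}
\Psi_f(h)=\Psi_{f^\circ}(h)+\sfE(\Psi_{\tilde f}(h)\,|\,\pi)\qquad\forall h\in H.
\end{equation}
\end{prop}

\textbf{Proof}\quad The definition of a configuration is symmetric in the indices, so we may assume that $\ell=\ell_k$.

\quad\textbf{Step 1: the new configuration.}\quad Let $(\tilde X,\tilde\mu)$ be the relatively independent product of $(X,\mu)$ and $(X_1\times\cdots\times X_k,\lambda)$ over their common factor $X_k$. Write its points as $(x,y)$, and put $\pi(x,y):=x$. Define
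\[\tilde\tau_j:=\tau_j\times\tau_j^{\times k}\quad(j<k),\qquad\tilde\tau_k:=\tau_k\times\vec\tau.\]
In each case the two components preserve $\mu$ and $\lambda$ and induce the same action on $X_k$, so their product preserves $\tilde\mu$. These $k$ actions agree on $\Delta$. Define factors, with the image measures $\tilde\mu_i$, by
\[\tilde\pi_i(x,y):=(\pi_i(x),y_i)\in X_i\times X_i\quad(i<k),\qquad\tilde\pi_k(x,y):=y.\]
All the actions descend to these factors.

Consider a tuple of bounded functions of the form
\[\tilde f=(a_1\otimes b_1,\ldots,a_{k-1}\otimes b_{k-1},w),\qquad w\in L^\infty(\lambda).\]
Put $b:=b_1\otimes\cdots\otimes b_{k-1}\otimes1$. Then
\[\Psi_{\tilde f}(h)(x,y)=\prod_{i<k}(\tau_i^ha_i)(\pi_i(x))\cdot\big(\vec\tau^{\,h}(bw)\big)(y).\]
The projection to $y_k$ intertwines $\vec\tau$ with $\tau_k$, so relative independence gives
\begin{equation}\label{eq:key}
\sfE(\Psi_{\tilde f}(h)\,|\,\pi)=\Psi_{(a_1,\ldots,a_k)}(h),\qquad\hbox{where }a_k:=\sfE_\lambda(bw\,|\,y_k).
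\end{equation}
Integrate this and apply~(\ref{eq:conf}). We find that
\[\int_H\int_{\tilde X}\Psi_{\tilde f}\,\d\tilde\mu\,\d\nu_n'\to\int a_1\otimes\cdots\otimes a_k\,\d\lambda=\int\tilde f^\otimes\,\d\tilde\lambda\qquad\forall(\nu_n')\in\mathcal N,\]
where $\tilde\lambda$ is the image of the relative product $\lambda\otimes_{X_k}\lambda$ under
\[(z,y)\mapsto\big((z_1,y_1),\ldots,(z_{k-1},y_{k-1}),y\big).\]
If all entries of $\tilde f$ except the $i^{\mathrm{th}}$ equal $1$, then the left-hand side is constantly $\int\tilde f_i\,\d\tilde\mu_i$. So $\tilde\lambda$ is a coupling of the $\tilde\mu_i$. The convergence therefore extends to all bounded tuples, by approximating each entry in $L^1(\tilde\mu_i)$ with uniformly bounded sums of products.

The actions $\tilde\tau_j^{\times k}$ for $j<k$, $\tilde\tau_k^{\times k}$ and $\tilde\tau_1\times\cdots\times\tilde\tau_k$ are the images, respectively, of the following actions on pairs $(z,y)$:
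\[\tau_j^{\times k}\times\tau_j^{\times k},\qquad\tau_k^{\times k}\times\vec\tau,\qquad\vec\tau\times\vec\tau.\]
In each case both components preserve $\lambda$ and they induce the same action on $X_k$. Hence all of them preserve $\tilde\lambda$, and we have a configuration.

\quad\textbf{Step 2: the decomposition.}\quad Let $\fr H$ be the range of $\sfE_{P_{\ell+1}}$, and now take $b:=f_1\otimes\cdots\otimes f_{k-1}\otimes1$. The bounded operator
\[B:L^2(\mu_k)\to\fr H,\qquad B\phi:=\sfE_{P_{\ell+1}}(f_1\otimes\cdots\otimes f_{k-1}\otimes\phi),\]
has adjoint $B^*w=\sfE_\lambda(bw\,|\,y_k)$. We have $L^2(\mu_k)=\ker B\oplus\overline{B^*\fr H}$, and bounded functions are dense in $\fr H$. So there is a bounded $w\in\fr H$ with $\|B(f_k-B^*w)\|_2\le\eps$. Put
\[f^\circ:=(f_1,\ldots,f_{k-1},f_k-B^*w),\qquad\tilde f:=(f_1\otimes f_1,\ldots,f_{k-1}\otimes f_{k-1},w).\]
Since $\ell$ is the smallest of the $\ell_i$, the bounded function $bw$ is $\vec\tau(P_\ell)$-invariant. So $B^*w$ is bounded and $\tau_k(P_\ell)$-invariant, and $f^\circ$ has the same level as $f$. For $i<k$, the action $\tilde\tau_i$ on $X_i\times X_i$ is $\tau_i\times\tau_i$, while $\tilde\tau_k$ acts on the last factor by $\vec\tau$. So $\tilde f$ has level $(\ell_1,\ldots,\ell_{k-1},\ell+1)$. Finally,~(\ref{eq:decomp}) follows from~(\ref{eq:key}) and linearity in the last entry. \qed

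\subsection{Closing the induction}

\textbf{Proof of Theorem~\ref{thm:flag}}\quad We first show, by induction on the depth, that in every configuration the limits
\[A_f(h):=\lim_n\int\Psi_f(gh)\,\d\nu_n(g),\qquad h\in H,\]
exist in $L^2(\mu)$ and satisfy
\begin{equation}\label{eq:sym}
A_f(p)=A_f(e)\quad\forall p\in P,\qquad A_f(d)=\tau_1^dA_f(e)\quad\forall d\in\Delta.
\end{equation}

At depth zero, $\Psi_f$ is a bounded continuous function on $H/P$, where $\nu_n\to\delta_e$. So $A_f=\Psi_f$, and~(\ref{eq:sym}) holds because the actions agree on $\Delta$.

At positive depth, apply Proposition~\ref{prop:ext}. Lemma~\ref{lem:small} for $f^\circ$ and the inductive hypothesis for $\tilde f$ give
\[\limsup_n\Big\|\int\Psi_f(gh)\,\d\nu_n(g)-\sfE(A_{\tilde f}(h)\,|\,\pi)\Big\|_2\le\eps\qquad\forall h\in H.\]
As $\eps$ is arbitrary, the averages are Cauchy. The conditional expectation intertwines the actions of $\Delta$, so~(\ref{eq:sym}) for $\tilde f$ implies~(\ref{eq:sym}) for $f$ up to an error of $2\eps$, and hence exactly. This completes the induction.

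Now let $(\nu_n')\in\mathcal N$ be another sequence. By what we have just proved, applied with its own chain, it has limits $A_f'$ satisfying~(\ref{eq:sym}) in every configuration. So Lemma~\ref{lem:vdC} applies to it with $U=P$, and gives
\begin{equation}\label{eq:other}
\|A_f'(e)\|_2\le\|\sfE_Pf^\otimes\|_2\le\|\sfE_{P_{\ell+1}}f^\otimes\|_2\qquad\forall\ell<m.
\end{equation}
We prove that $A_f(e)=A_f'(e)$ by a second induction on the depth, still measured with the chain of $(\nu_n)$. At depth zero both sides equal $\Psi_f(e)$. At positive depth we use~(\ref{eq:decomp}). The two limits for $\tilde f$ agree, and the two limits for $f^\circ$ have norm at most $\eps$, by Lemma~\ref{lem:small} and~(\ref{eq:other}) respectively. So $\|A_f(e)-A_f'(e)\|_2\le2\eps$ for every $\eps>0$.

In the initial configuration, these conclusions are exactly those of Theorem~\ref{thm:flag}. \qed

\section{Further questions}

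Parts (b) and (c) of Corollary~\ref{cor:main} suggest a common generalization, which we have not proved.

\begin{ques}
Let $G$ be any connected Lie group, and let each $\g_i$ be a finite product of curves $\exp(p(t)Z)$, with $p$ a real polynomial and $Z\in\fr g$ arbitrary. Do the averages $\barint_0^T\prod_i\tau^{\g_i(t)}f_i\,\d t$ always converge in $L^2(\mu)$?
\end{ques}

The obstacle is the presence of non-real eigenvalues. Already for $k=1$ and a circle subgroup of $\mathrm{SO}(3)$ the limit need not be equivariant, so the Furstenberg self-joining need not be $\Delta$-invariant. One would presumably have to work with families of couplings indexed by a torus.

Theorem~\ref{thm:poly} and the proof of its part (iii) show that every polynomial average has the same limit as a one-parameter average in a nilpotent subgroup. Any description of limits for nilpotent flows therefore carries over to all Lie groups. It would be interesting to express the limit directly in terms of the Lie algebra of $P(\vec\g)$.

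Condition~(\ref{eq:gap}) is sharp for Ces\`aro averages in $\bbR^D$, but for other groups we have shown only that it is sufficient. One may ask for an exact criterion. Lastly, our argument gives no rate of convergence and says nothing about convergence almost everywhere.

\begin{thebibliography}{99}

\bibitem{Aus10} T.~Austin. On the norm convergence of non-conventional ergodic averages. \emph{Ergodic Theory Dynam. Systems} 30 (2010).

\bibitem{Aus12} T.~Austin. Norm convergence of continuous-time polynomial multiple ergodic averages. \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem{Aus13} T.~Austin. Equidistribution of joinings under off-diagonal polynomial flows of nilpotent Lie groups. arXiv:1105.5612.

\bibitem{BerLei} V.~Bergelson and A.~Leibman. Failure of the Roth theorem for solvable groups of exponential growth. \emph{Ergodic Theory Dynam. Systems} 24 (2004).

\bibitem{BLM} V.~Bergelson, A.~Leibman and C.~G.~Moreira. From discrete- to continuous-time ergodic theorems. arXiv:1109.1800.

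\bibitem{BMR} V.~Bergelson, J.~Moreira and F.~K.~Richter. Multiple ergodic averages along functions from a Hardy field: convergence, recurrence and combinatorial applications. \emph{Adv. Math.} 443 (2024).

\bibitem{BSX} M.~Bersudsky, N.~A.~Shah and H.~Xing. Equidistribution of polynomially bounded o-minimal curves in homogeneous spaces. arXiv:2407.04935.

\bibitem{BruGan} Yu.~A.~Brudnyi and M.~I.~Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR Izv.} 7 (1973).

\bibitem{DKKST} S.~Donoso, A.~Koutsogiannis, B.~Kuca, W.~Sun and K.~Tsinas. Seminorm estimates and joint ergodicity for pairwise independent Hardy sequences. arXiv:2410.15130.

\bibitem{Fra10} N.~Frantzikinakis. Multiple recurrence and convergence for Hardy sequences of polynomial growth. arXiv:0903.0042.

\bibitem{Fra23} N.~Frantzikinakis. Joint ergodicity of sequences. \emph{Adv. Math.} 417 (2023).

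\bibitem{HSX} W.~Huang, S.~Shao and R.~Xiao. Pointwise convergence of some continuous-time polynomial ergodic averages. arXiv:2310.16780.

\bibitem{Lei} A.~Leibman. Multiple recurrence theorem for measure preserving actions of a nilpotent group. \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem{Liu} Z.~Liu. Norm convergence of generalized polynomial ergodic averages. arXiv:2612.02228.

\bibitem{Moo} C.~C.~Moore. The Mautner phenomenon for general unitary representations. \emph{Pacific J. Math.} 86 (1980), 155--169.

\bibitem{Moz} S.~Mozes. Mixing of all orders of Lie groups actions. \emph{Invent. Math.} 107 (1992).

\bibitem{PetSte} Y.~Peterzil and C.~Steinhorn. Definable compactness and definable subgroups of o-minimal groups. \emph{J. London Math. Soc.} 59 (1999).

\bibitem{Ros} M.~Rosenlicht. Hardy fields. \emph{J. Math. Anal. Appl.} 93 (1983).

\bibitem{Sha} N.~A.~Shah. Limit distributions of polynomial trajectories on homogeneous spaces. \emph{Duke Math. J.} 75 (1994).

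\bibitem{Tao} T.~Tao. Norm convergence of multiple ergodic averages for commuting transformations. \emph{Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem{Tsi} K.~Tsinas. Joint ergodicity of Hardy field sequences. arXiv:2109.07941.

\bibitem{Wal} M.~N.~Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.} 175 (2012).

\bibitem{Zor} P.~Zorin-Kranich. Norm convergence of multiple ergodic averages on amenable groups. \emph{J. Anal. Math.} 130 (2016).

\end{thebibliography}

\end{document}
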